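\documentclass[12pt,english,a4paper]{smfart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{smfthm}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Qpbar}{\overline{\mathbf{Q}}_p}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Rt}{\widetilde{R}}
\newcommand{\Zt}{\widetilde{Z}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\unr}{\mathrm{unr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dcroc}[1]{[\![ #1 ]\!]}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}


\title[Manin-Mumford and Tate-Voloch for $p$-adic dynamical systems]{Manin-Mumford and Tate-Voloch \\ for $p$-adic dynamical systems}
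\author{Claude}
\date{Autonomous unpublished manuscript}
\alttitle{Manin-Mumford et Tate-Voloch pour les syst\`emes dynamiques $p$-adiques}

\begin{document}

\begin{abstract}
Let $P_1,\dots,P_n$ be noninvertible power series over the integers of a $p$-adic field, acting coordinatewise on the open unit polydisk. Assume that their iterates have simple roots, and that each $P_i$ has inseparable or tamely ramified reduction. We prove the analogues of the Manin-Mumford and Tate-Voloch conjectures for this dynamical system: the preperiodic points that lie on, or close enough to, a formal subvariety $X$ belong to finitely many special subvarieties of $X$. Special subvarieties are built from points, invariant curves and subgroups of products of formal groups, so that a relation involving three coordinates in an essential way forces the existence of a formal group. The proof combines a lower bound for the degrees of iterated extensions with a study of the critical points of Lubin's logarithm.
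\end{abstract}

\begin{altabstract}
Soient $P_1,\dots,P_n$ des s\'eries non inversibles \`a coefficients entiers dans un corps $p$-adique, dont les it\'er\'ees sont \`a racines simples et dont les r\'eductions sont ins\'eparables ou mod\'er\'ement ramifi\'ees. Nous d\'emontrons les analogues des conjectures de Manin-Mumford et de Tate-Voloch pour leur action sur le polydisque unit\'e ouvert. Les sous-vari\'et\'es sp\'eciales s'obtiennent \`a partir de points, de courbes invariantes et de sous-groupes de produits de groupes formels.
\end{altabstract}

\maketitle

\tableofcontents

\setlength{\baselineskip}{18pt}

\section*{Introduction}

Fix a prime $p$ and a finite extension $K$ of $\Qp$, and let $D$ be the open unit disk of $\Qpbar$. Consider a series $P(T) \in T \cdot \OO_K\dcroc{T}$ of finite Weierstrass degree $d$, with $P'(0) \in \MM_K \setminus \{0\}$. All its orbits in $D$ tend to $0$, so its preperiodic points are the roots of its iterates. We denote the set of these roots by $\Lambda(P)$.

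The model case is that of an endomorphism of a formal group, for which $\Lambda(P)$ is the group of torsion points. Lubin suggested in \cite{L94} that a formal group is responsible whenever $P$ has enough symmetries. Berger proved in \cite{B16} a statement of this kind for iterated extensions: a Galois tower of iterated preimages of a uniformizer under a polynomial lift of Frobenius comes, up to a finite extension, from a relative Lubin-Tate group. His proof begins by converting coincidences between the preimages into identities between power series over $\OO_K$. In this article we ask for \emph{all} the power series relations, in any number of variables, between the roots of the iterates of such series, and for the role of formal groups in them.

We call $P$ \emph{simple} if it is as above and all the roots of its iterates are simple. This is the usual hypothesis in Lubin's conjecture (see \cite{Sar}). We call $P$ \emph{admissible} if it is simple and if either $P'(T) \equiv 0 \bmod{\MM_K}$ or $p \nmid d$. For instance, every simple series that lifts a power of Frobenius is admissible.

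Take admissible series $P_1,\dots,P_n$, and let $F=(P_1,\dots,P_n)$ act on $D^n$. Its set of preperiodic points is $\Lambda = \Lambda(P_1) \times \cdots \times \Lambda(P_n)$. A \emph{subvariety} of $D^n$ is the zero set of an ideal of $\OO_{K'}\dcroc{T_1,\dots,T_n}$, for some finite extension $K'$ of $K$. A subvariety is \emph{special} if it is an irreducible component of a product $\prod_J Z_J$, where $J$ runs through a partition of $\{1,\dots,n\}$ and each $Z_J \subset D^J$ is of one of the following types, for some $j \geq 0$.
\begin{enumerate}
\item[(a)] \emph{Roots.} We have $J=\{i\}$, and $Z_J$ is the set of roots of $P_i^{\circ j}$.
\item[(b)] \emph{Invariant curves.} For some $b \in J$, the set $Z_J$ is defined by $P_i^{\circ j}(x_i) = h_i(x_b)$ for $i \in J \setminus \{b\}$. Here $h_i \in T \cdot \OO_{K'}\dcroc{T}$ satisfies $h_i'(0) \neq 0$ and $h_i \circ P_b^{\circ e_b} = P_i^{\circ e_i} \circ h_i$, for some positive integers $(e_i)_{i \in J}$.
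\item[(c)] \emph{Subgroups.} Each $P_i$ with $i \in J$ is an endomorphism of a formal group $S_i$ over $\OO_K$. For some $B \subset J$, the set $Z_J$ is defined by $P_i^{\circ j}(x_i) = \Phi_i((x_b)_{b \in B})$ for $i \in J \setminus B$, where $\Phi_i : \prod_{b \in B} S_b \to S_i$ is a homomorphism over $\OO_{K'}$.
\end{enumerate}

\begin{enonce*}{Theorem A}
Let $P_1,\dots,P_n$ be admissible, and let $X \subset D^n$ be the zero set of $G_1,\dots,G_s \in \OO_K\dcroc{T_1,\dots,T_n}$. There exist $\eps>0$ and finitely many special subvarieties $Z_1,\dots,Z_t \subset X$ such that every $\xi \in \Lambda$ with $\max_l |G_l(\xi)| < \eps$ belongs to $Z_1 \cup \dots \cup Z_t$.
\end{enonce*}

This is theorem \ref{main}. It contains a Manin-Mumford statement: the preperiodic points are Zariski dense in an irreducible subvariety if and only if that subvariety is special. It also contains the analogue of the conjecture of Tate and Voloch \cite{TV}: the nonzero values taken on $\Lambda$ by an element of $\OO_K\dcroc{T_1,\dots,T_n}$ are bounded away from $0$.

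The earlier results of this type for power series assume that a formal group is given. They are due to Monsky \cite{Mon} and Serban \cite{S18} for formal tori, and to Berger \cite{B18} and Serban \cite{S20} for more general formal groups; see also \cite{SS} for series that are isogenous to endomorphisms. Serban asks in \cite{S20} whether a formal group is needed for such results to hold. Theorem A shows that it is not, and it detects the group when there is one. For \emph{algebraic} subvarieties, the dynamical Manin-Mumford problem for split maps was solved by Ghioca, Nguyen and Ye \cite{GNY} using heights, which are not available for power series. Xie \cite{Xie} proved Manin-Mumford and Tate-Voloch theorems for the periodic points of algebraic lifts of Frobenius, and Schmidt \cite{Sch} studied small orbits of polynomials by local methods.

We record two consequences, which are corollaries \ref{invariant} and \ref{common}. The first is an analogue of Medvedev and Scanlon's description \cite{MS} of the invariant varieties of split polynomial maps. The second is an analogue of a theorem of Baker and DeMarco \cite{BD}, and extends theorem A of \cite{B18} beyond formal groups.

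\begin{enonce*}{Theorem B}
If $P_1,\dots,P_n$ are admissible, then every irreducible subvariety of $D^n$ that is preperiodic under $F$ is special.
\end{enonce*}

\begin{enonce*}{Theorem C}
If $P$ and $Q$ are admissible and $\Lambda(P) \cap \Lambda(Q)$ is infinite, then $P$ and $Q$ commute. They have a common iterate, or are endomorphisms of the same formal group.
\end{enonce*}

Let us describe the proof of theorem A. For a formal group, one can use an idea of Boxall \cite{Box}: a torsion point of large order has conjugates that differ from it by points of small order. We replace this by the following statement about iterated extensions. It is the only step that uses the hypothesis on the reductions of the $P_i$.

\begin{enonce*}{Theorem D}
Let $P_1,\dots,P_n$ be admissible. For every $N \geq 1$, there exists $j \geq 0$ such that $[K(\xi):K(F^{\circ j}(\xi))] \geq N$ for all $\xi \in \Lambda$ whose coordinates are all close enough to $1$ in absolute value.
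\end{enonce*}

Suppose now that $Z$ is approached generically by preperiodic points. By theorem D, the degree of $F^{\circ j}$ on $Z$ is unbounded, so that some coordinates take more and more values on its fibers. We show that the logarithms $L_i$ which Lubin attaches to the $P_i$ span a space of dimension $\dim Z$ on $Z$. If one of the coordinates in question belongs to a series with a critical point, we follow the critical points along the fibers and reduce to a curve. Otherwise the forms $dL_i$ are bounded for these coordinates, and $Z$ is stable under a flow, which we straighten out by a change of variables.

It then remains to classify the subvarieties that are linear in the logarithms. This is where formal groups get constructed. The case of curves requires an analogue of Ritt's theorem \cite{Rit} on commuting rational functions.

\begin{enonce*}{Theorem E}
Let $P$ be simple, and let $Q \in T \cdot \OO_K\dcroc{T}$ be a nonzero series that commutes with $P$. Either $Q^{\circ a} = P^{\circ b}$ for some $a \geq 1$ and $b \geq 0$, or $P$ and $Q$ are endomorphisms of a formal group over $\OO_K$.
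\end{enonce*}

For invertible $Q$, this is Lubin's conjecture for series with simple roots. Cases of it were obtained by other methods in \cite{Spe}, \cite{B19} and \cite{Deb}.

Our arguments do not cover series whose reduction is separable and wildly ramified, and they cover multiple roots only to the extent of remark \ref{semiconj}. We finish with the example of $P(T)=pT+T^2$.

\section{Lubin's logarithm}
\label{seclog}

Let $\pi$ be a uniformizer of $K$, and write $|x|=p^{-\val(x)}$ with $\val(p)=1$. A power series is \emph{integral} if its coefficients have absolute value $\leq 1$, and \emph{bounded} if it is a constant times an integral series. Integral series are $1$-Lipschitz. By Weierstrass preparation, a nonzero bounded $f \in K\dcroc{T}$ has finitely many zeroes in $D$, and as $|x| \to 1$, $|f(x)|$ tends to the largest absolute value of its coefficients. Likewise, an element of $T \cdot \OO_K\dcroc{T}$ that is nonzero modulo $\pi$ maps $D$ onto $D$.

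In this {\S} and the next, $P$ is simple of Weierstrass degree $d$, and $\lambda=P'(0)$.

\begin{prop}\label{lubin}
The sequence $P^{\circ j}/\lambda^j$ converges, uniformly on closed subdisks of $D$, to a series $L=L_P \in T+T^2K\dcroc{T}$. A series $Q \in T \cdot K\dcroc{T}$ commutes with $P$ if and only if $L \circ Q = Q'(0) \cdot L$.
\end{prop}

\begin{proof}
This is contained in \S\S 1--2 of \cite{L94}.
\end{proof}

As $L$ is injective near $0$, we have $L(x)=L(y)$ if and only if $P^{\circ j}(x)=P^{\circ j}(y)$ for $j \gg 0$. In particular the zero set of $L$ is $\Lambda(P)$. This set is infinite, so $L$ is unbounded, and it meets each closed subdisk in a finite set. If $h \in T \cdot \OO_K\dcroc{T}$ and $L \circ h$ is unbounded, then $h$ is nonzero modulo $\pi$.

Fix $r_0 \in |\Qpbar^\times|$ with $r_0<1$, larger than the absolute values of the roots of $P$. We have $|P(x)|=|x|^d$ for $|x| \geq r_0$. The \emph{level} of $\xi \in \Lambda(P)$ is the least $m$ such that $P^{\circ m}(\xi)=0$.

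\begin{lemm}\label{discrete}
The distances between distinct points of $\Lambda(P)$ are bounded away from $0$. As $\xi$ runs through $\Lambda(P) \setminus \{0\}$, the number $d^m \val(\xi)$, where $m$ is the level of $\xi$, takes finitely many values.
\end{lemm}

\begin{proof}
Since $P$ is $1$-Lipschitz, it suffices to consider $\xi \neq \xi'$ with $P(\xi)=P(\xi')$. Taylor's formula then gives $|\xi-\xi'| \geq |P'(\xi)|$. The series $P'$ does not vanish on $\Lambda(P)$, and $|P'(x)|$ has a nonzero limit as $|x| \to 1$, which proves the first claim. For the second, $d^m \val(\xi)$ does not change when $\xi$ is replaced by $P(\xi)$, unless $|\xi|<r_0$.
\end{proof}

\begin{lemm}\label{crit}
The order of vanishing of $(P^{\circ j})'$ at $x \in D$ is at most that of $L'$, with equality for $j \gg 0$. The critical values of $L$ are the numbers $\lambda^{-i}L(c)$ with $i \geq 0$ and $P'(c)=0$. They are nonzero, and each fiber of $L$ contains finitely many critical points.
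\end{lemm}

\begin{proof}
The first claim follows from $\lambda^j L' = (L' \circ P^{\circ j}) \cdot (P^{\circ j})'$. Hence $x$ is critical for $L$ if and only if some $P^{\circ i}(x)$ is one of the finitely many zeroes $c$ of $P'$, and then $L(x)=\lambda^{-i}L(c)$. We have $L(c) \neq 0$ because $P$ is simple, so $L(x)$ and $c$ determine $i$.
\end{proof}

For rational $t>0$, let $\|f\|_t$ be the supremum of $|f|$ on the disk $\val(x) \geq t$. This norm is multiplicative.

\begin{lemm}\label{growth}
There exist $\kappa \geq 0$ and $C>0$ such that $C^{-1} t^{-\kappa} \leq \|L'\|_t \leq C t^{-\kappa}$ for $t \leq 1$.
\end{lemm}

\begin{proof}
For small $t$ we have $\|P'\|_t = \mu p^{-et}$ with constants $\mu \geq |\lambda|$ and $e \geq 0$. Therefore $\|L'\|_t = \mu |\lambda|^{-1} p^{-et} \|L'\|_{dt}$, and we take $\kappa$ such that $d^\kappa = \mu/|\lambda|$.
\end{proof}

We say that $P$ is \emph{\'etale} if $P'$, or equivalently $L'$, has no zero in $D$. In this case $P'/\lambda$ and $L'$ belong to $1+T\OO_K\dcroc{T}$, so the derivation $\partial = L'(X)^{-1} d/dX$ preserves $\OO_K\dcroc{X}$. Its flow is $\tau(X,s) = \sum_{i \geq 0} \partial^i(X) s^i/i!$.

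\begin{lemm}\label{flow}
Let $P$ be \'etale. If $x \in D$ and $|s| \leq |p|^2$, then $\tau(x,s)$ converges, $|\tau(x,s)-x|=|s|$ and $L(\tau(x,s))=L(x)+s$. If $\eps \leq |p|^2$, then $|L(x)| \leq \eps$ if and only if $x$ is within $\eps$ of a point of $\Lambda(P)$.
\end{lemm}

\begin{proof}
We have $|s^i/i!|<|s|$ for $i \geq 2$ and $s \neq 0$, and the first assertion follows from Taylor's formula. If $|L(x)| \leq \eps$, then $\tau(x,-L(x)) \in \Lambda(P)$. Conversely, the integrality of $L'$ implies that $|L(x)-L(y)| \leq |x-y|$ when $|x-y| \leq |p|^2$.
\end{proof}

\section{Construction of formal groups}
\label{secfg}

Let $S(X,Y)=L^{\circ -1}(L(X)+L(Y))$. We say that $P$ \emph{comes from a formal group} if $S$ is integral. In this case $S$ is a formal group over $\OO_K$ with logarithm $L$, and every element of $T \cdot \OO_K\dcroc{T}$ that commutes with $P$ is an endomorphism of $S$.

\begin{prop}\label{three}
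Let $L_1$ and $L_2$ be the logarithms of two simple series. Suppose that there is an integral series $\Phi(X,Y)$ with $\Phi(0,0)=0$ and $L(\Phi(X,Y)) = aL_1(X)+bL_2(Y)$, where $ab \neq 0$. Then $P$ comes from a formal group.
\end{prop}

\begin{proof}
The series $g(X)=\Phi(X,0)$ and $h(Y)=\Phi(0,Y)$ are nonzero modulo $\pi$, so they map $D$ onto $D$. Since $L'(g(x)) \cdot (\partial \Phi/\partial Y)(x,0)=b$ for all $x \in D$, the series $P$ is \'etale. It follows that $S(X,Y)=\tau(X,L(Y))=\sum_i S_i(X)Y^i$ with each $S_i$ bounded.

For $x \in D$ we have $\Phi(x,Y)=S(g(x),h(Y))$ as series in $Y$. Indeed both sides have constant term $g(x)$ and the same image under $L$, and $L'(g(x)) \neq 0$. The coefficient of $Y^i$ in $S(X,h(Y))$ is therefore a bounded series of absolute value $\leq 1$ on $g(D)=D$, and it is integral. Now $S(X,h(Y)) = \sum_i S_i(h(Y))X^i$ by symmetry, so $|S_i| \leq 1$ on $h(D)=D$ and $S_i$ is integral.
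\end{proof}

We can now prove theorem E.

\begin{theo}\label{ritt}
Let $Q \in T \cdot \OO_K\dcroc{T}$ be a nonzero series that commutes with $P$. Either $Q^{\circ a}=P^{\circ b}$ for some $a \geq 1$ and $b \geq 0$, or $P$ comes from a formal group.
\end{theo}

\begin{proof}
Let $\nu=Q'(0)$, so that $L \circ Q=\nu L$ and $\nu \neq 0$. If $\nu$ and $\lambda$ are multiplicatively dependent, we are in the first case. Assume that they are not. The map $Q$ is onto, and $\nu L'=(L' \circ Q) \cdot Q'$, so the set of critical values of $L$ is stable under division by $\nu$. By lemma \ref{crit}, this set avoids $0$ and is finite modulo $\lambda^{\ZZ}$. It is therefore empty, and $P$ is \'etale.

Choose $a \geq 1$ and $b \geq 0$ such that $\alpha=\nu^a/\lambda^b$ belongs to $1+\MM_K$. Choose $\delta>0$ such that $\delta |L| \leq |p|^2$ on the disk $D_0=\{|x| \leq r_0\}$. As $\alpha$ is not a root of unity, we can write
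\[ \alpha^{p^k}-1 = c_k \lambda^{m_k}, \qquad |\lambda|\delta < |c_k| \leq \delta, \qquad m_k \to +\infty. \]
After passing to a subsequence, $c_k$ tends to some $c \in K^\times$. Let $Q_k=Q^{\circ ap^k}$, $U_k=P^{\circ bp^k}$ and $W_k=P^{\circ m_k} \circ U_k$. We have $L \circ Q_k = L \circ U_k + c_k \cdot L \circ W_k$. The set $W_k^{-1}(D_0)$ is a closed disk around $0$, and on this disk
\begin{equation}\label{eqflow}
Q_k(x) = \tau\big(U_k(x), c_k L(W_k(x))\big),
\end{equation}
because both sides are holomorphic and they agree near $0$.

Write $\tau(X,cL(Y)) = \sum_i f_i(c;X)Y^i$. Each $f_i$ is a polynomial in $c$ whose coefficients are bounded series in $X$. We prove by induction on $i$ that $f_i(c;X)$ is integral. If this is known for all $l<i$, then the $f_l(c_k;X)$ with $l<i$ are integral for $k \gg 0$, and so is
\[ Q_k - \sum_{l<i} f_l(c_k;U_k) \cdot W_k^l. \]
By (\ref{eqflow}), this series vanishes to order $\geq i$ at each zero of $W_k$. These zeroes are simple, so by Weierstrass division the series is divisible by $W_k^i$ in $\OO_K\dcroc{T}$. At a zero $x$ of $W_k$, the quotient takes the value $f_i(c_k;U_k(x))$. Hence $|f_i(c_k;\xi)| \leq 1$ for every root $\xi$ of $P^{\circ m_k}$. Letting $k \to +\infty$, we get $|f_i(c;\xi)| \leq 1$ for all $\xi \in \Lambda(P)$. The bounded series $f_i(c;X)$ is therefore integral.

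We conclude by applying proposition \ref{three} to $\Phi(X,Y)=\tau(X,cL(Y))$, which satisfies $L(\Phi(X,Y))=L(X)+cL(Y)$.
\end{proof}

\section{Formal varieties}
\label{secvar}

Let $R$ be a complete noetherian local domain that dominates $\OO_K$ and has finite residue field. The \emph{variety} with ring $R$ is the set $Z$ of $K$-algebra maps from $R[1/p]$ to the finite extensions of $K$ in $\Qpbar$. Its dimension is $r=\dim R-1$. We denote by $\KK$ the fraction field of $R$. The normalization $\Rt$ is finite over $R$, and is the ring of a variety $\Zt$. We use the following standard facts.
\begin{enumerate}
\item[(V1)] A local map $R_0 \to R_1$ of such rings is finite if the radical of $\MM_{R_0}R_1$ is $\MM_{R_1}$. Thus $R$ is finite over $\OO_K\dcroc{t_1,\dots,t_r}$ for any system of parameters $\pi,t_1,\dots,t_r$. Derivations and differentials are always the continuous ones. Over $\KK$ they have bases $\partial/\partial t_l$ and $dt_l$, and their formation commutes with finite extensions.
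\item[(V2)] If $R_0 \subset R_1$ is finite, then $Z_1 \to Z_0$ is onto, with fibers of bounded cardinality. If $R_0$ is normal and $\chi \in R_0[Y]$ is the minimal polynomial of $y \in R_1$, then the roots of the specialization of $\chi$ at $z \in Z_0$ are the values of $y$ on the fiber of $z$. If $y \in \MM_{R_1}$, the nonleading coefficients of $\chi$ lie in $\MM_{R_0}$.
\item[(V3)] Given countably many nonzero elements of $R$, there is a point of $Z$ at which none of them vanishes (take norms to $\OO_K\dcroc{t}$ and use Baire's theorem).
\item[(V4)] The set $Z$ is the set of $\Qpbar$-points of a reduced and irreducible rigid analytic space (\S 7 of \cite{dJ} and theorem 2.3.1 of \cite{Con}). An analytic function on it that vanishes near one point is therefore zero.
\end{enumerate}

A subvariety of $D^n$ has finitely many irreducible components, each defined over a finite extension of $K$. We enlarge $K$ freely. An irreducible subvariety $Z \subset D^n$ then has a ring $R=\OO_K\dcroc{T_1,\dots,T_n}/\pp$ such that $K$ is algebraically closed in $\KK$. We denote by $x_i$ the image of $T_i$ in $R$.

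\begin{lemm}\label{annulus}
If $y \in \MM_R$ is not nilpotent modulo $\pi$, then $y(Z)$ contains every $c \in D$ with $|c|$ close enough to $1$.
\end{lemm}

\begin{proof}
Let $\chi(t;Y)=\sum_l \chi_l(t)Y^l$ be the minimal polynomial of $y$ over $\OO_K\dcroc{t}$, and let $l$ be the least index such that $\pi \nmid \chi_l$. By hypothesis $l<\deg \chi$, so $\chi_l$ is not a unit. If $c \neq 0$ and $|c|^l>|\pi|$, then $c^{-l}\chi(t;c)$ is integral, and congruent to $\chi_l(t)$ modulo the maximal ideal of $\OO_{K(c)}$. Being a nonunit with nonzero reduction, it has a zero in $D^r$, and we apply (V2).
\end{proof}

\begin{lemm}\label{finite}
Let $y,y_1,\dots,y_s \in \MM_R$, and let $L,L_1,\dots,L_s$ be logarithms of simple series. If $L(y)$ is a linear combination of the $L_i(y_i)$ on $Z$, then $y$ belongs to the radical of $(\pi,y_1,\dots,y_s)$.
\end{lemm}

\begin{proof}
Suppose that a prime $\qq$ contains $\pi$ and the $y_i$ but not $y$. Choose a discrete valuation of $\KK$ centered at $\qq$, and $N$ such that the elements $u_i=y_i^N/\pi$ have positive valuation. The center of this valuation on $R_1=R[u_1,\dots,u_s]$ is the kernel of a surjection $R_1 \to R/\qq$. Complete $R_1$ at the preimage of the maximal ideal. The result is flat over $\OO_K$ and still surjects onto $R/\qq$. Let $R'$ be its quotient by a minimal prime contained in the kernel. It is the ring of a variety $Z'$ that maps to $Z$.

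On $Z'$ we have $|y_i| \leq |\pi|^{1/N}$, so $L(y)$ is bounded. But $y$ is not nilpotent modulo $\pi$ in $R'$. By lemma \ref{annulus}, $L$ is then bounded near the boundary of $D$, which is false.
\end{proof}

\begin{lemm}\label{descent}
Let $R_0 \subset R_1$ be finite with $R_0$ normal, let $y \in \MM_{R_1}$ and let $P$ be simple. If $L_P(y)$ is constant on the fibers of $Z_1 \to Z_0$, then $P^{\circ j}(y) \in R_0$ for $j \gg 0$.
\end{lemm}

\begin{proof}
Let $R_2$ be the integral closure of $R_0$ in a Galois closure of the fraction field of $R_1$, and let $y' \in R_2$ be a conjugate of $y$. We have $L_P(y)=L_P(y')$ on $Z_2$, so every point of $Z_2$ is a zero of some $P^{\circ j}(y)-P^{\circ j}(y')$. By (V3), one of these elements is zero. Hence $P^{\circ j}(y)$ is Galois invariant for $j \gg 0$.
\end{proof}

\begin{lemm}\label{loja}
Let $Z \subset D^n$ be irreducible with ideal $\pp$, and let $t=(t_1,\dots,t_r)$ be elements of $\OO_K\dcroc{T_1,\dots,T_n}$ that form with $\pi$ a system of parameters of $R$. There exist $C,N>0$ and finitely many $H_a \in \pp$ with the following property. For every $\xi \in D^n$, there is $z \in Z$ with $t(z)=t(\xi)$ and $|z-\xi| \leq C \max_a |H_a(\xi)|^{1/N}$.
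\end{lemm}

\begin{proof}
Suppose that $N$ elements generate $R$ as an $\OO_K\dcroc{t}$-module. For $1 \leq a \leq nN$, let $y_a=\sum_i a^iT_i$, let $\chi_a(t;Y)$ be the minimal polynomial of its image in $R$, and let $H_a=\chi_a(t;y_a)$. By (V2), for each $a$ there is a point $z \in Z$ above $t(\xi)$ with $|y_a(z)-y_a(\xi)| \leq |H_a(\xi)|^{1/N}$. There are at most $N$ points above $t(\xi)$, so one of them works for $n$ values of $a$. Any $n$ of the linear forms $y_a$ are independent, and the lemma follows.
\end{proof}

\section{Special subvarieties}
\label{secspecial}

From now on $P_1,\dots,P_n$ are simple, with Weierstrass degrees $d_i$, derivatives $\lambda_i$ at $0$ and logarithms $L_i$. If $B$ is a set of indices, we write $x_B=(x_b)_{b \in B}$.

\begin{defi}
An irreducible subvariety $Z \subset D^n$ is \emph{linear} if the functions $L_i(x_i)$ on $Z$ span a $K$-vector space of dimension at most $\dim Z$.
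\end{defi}

Suppose that $Z$ is linear. Choose $B$ such that the $L_b(x_b)$ with $b \in B$ form a basis of this space, and write $L_i(x_i)=\sum_{b \in B} a_{ib}L_b(x_b)$. By lemma \ref{finite}, the map $\OO_K\dcroc{T_B} \to R$ is finite. As $|B| \leq \dim Z$, it is also injective. Thus $Z \to D^B$ is finite and surjective, and \emph{a point of $Z$ is preperiodic as soon as its coordinates in $B$ are}. In particular $Z \cap \Lambda$ is Zariski dense in $Z$.

\begin{theo}\label{linspecial}
An irreducible subvariety of $D^n$ is linear if and only if it is special.
\end{theo}

\begin{proof}
A product $\prod_J Z_J$ as in the introduction is defined by equations $P_i^{\circ j_i}(x_i)=\Phi_i(x_B)$ for $i \notin B$. It is finite and flat over $D^B$, so its components have dimension $|B|$. Each $L_i \circ \Phi_i$ is a linear combination of the $L_b(T_b)$. This is clear for types (a) and (c). For type (b), the series $g=L_i \circ h_i \circ L_b^{\circ -1}$ satisfies $g(\lambda_b^{e_b}T)=\lambda_i^{e_i}g(T)$ and $g'(0) \neq 0$, so that $g(T)=g'(0)T$. Special subvarieties are therefore linear.

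Conversely, let $Z$ be linear, with $B$ and $a_{ib}$ as above. Lemma \ref{descent} provides $j$ and integral series $\Phi_i$ such that $P_i^{\circ j}(x_i)=\Phi_i(x_B)$ on $Z$ for all $i \notin B$. We then have
\begin{equation}\label{eqlin}
L_i \circ \Phi_i = \lambda_i^j \sum_{b \in B} a_{ib} L_b(T_b).
\end{equation}
In particular $\Phi_i(0) \in \Lambda(P_i)$, and after increasing $j$ we have $\Phi_i(0)=0$. By (\ref{eqlin}), $\Phi_i$ then involves only the variables $T_b$ for which $a_{ib} \neq 0$. Form the graph on $\{1,\dots,n\}$ in which $i \notin B$ is joined to $b \in B$ when $a_{ib} \neq 0$. The equations $P_i^{\circ j}(x_i)=\Phi_i(x_B)$ define a product $\prod_J Z_J$, indexed by the connected components of this graph, and $Z$ is an irreducible component of it. We must find the type of each $Z_J$. If $J \cap B$ is empty, it is (a).

Let $i$ be joined to $b$. Setting the other variables to $0$ in $\Phi_i$ gives $h \in T \cdot \OO_K\dcroc{T}$ with $L_i \circ h=cL_b$ and $c \neq 0$. By lemma \ref{descent} applied to $\OO_K\dcroc{h} \subset \OO_K\dcroc{T}$, there is $h^* \in T \cdot \OO_K\dcroc{T}$ such that $h^* \circ h=P_b^{\circ k}$ for some $k$. We have $L_b \circ h^*=c^*L_i$ with $c^* \neq 0$. If $P_i$ comes from a formal group $S_i$, then proposition \ref{three} applied to $h^* \circ S_i$ shows that $P_b$ comes from one too. The converse holds by using $h$. So either all the $P_i$ with $i \in J$ come from formal groups, or none does. In the first case the $\Phi_i$ are homomorphisms by (\ref{eqlin}), and $Z_J$ is of type (c).

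In the second case, proposition \ref{three} shows that no $\Phi_i$ with $i \in J \setminus B$ involves two variables, so that $J \cap B=\{b\}$. For $i \in J \setminus \{b\}$, the series $h^* \circ P_i \circ h$ commutes with $P_b$, and its derivative at $0$ is $\lambda_b^k\lambda_i$. By theorem \ref{ritt}, $\lambda_i$ and $\lambda_b$ are multiplicatively dependent. We can thus choose $e_i \geq 1$ such that $\lambda_i^{e_i}$ is the same for all $i \in J$. By (\ref{eqlin}), $\Phi_i \circ P_b^{\circ e_b}=P_i^{\circ e_i} \circ \Phi_i$, and $Z_J$ is of type (b).
\end{proof}

\section{Degrees of iterated extensions}
\label{secdeg}

For the rest of the article, the $P_i$ are admissible. This {\S} is devoted to theorem D.

\begin{theo}\label{degree}
For every $N \geq 1$, there exists $j \geq 0$ such that $[K(\xi):K(F^{\circ j}(\xi))] \geq N$ whenever all the coordinates of $\xi \in \Lambda$ have large enough level.
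\end{theo}

\begin{proof}
Let $m_i$ be the level of $\xi_i$, and let $I$ be the set of those $i$ for which $P_i' \equiv 0 \bmod{\pi}$.

Suppose that $i \notin I$, so that $p \nmid d_i$. If $\eta=P_i(\xi_i)$ satisfies $|\eta|>|\pi|$, then the reduction of $P_i(\eta^{1/d_i}T)/\eta$ is a nonzero multiple of $T^{d_i}$. By Hensel's lemma, $\xi_i/\eta^{1/d_i}$ is a unit in an unramified extension of $K(\eta^{1/d_i})$. This applies to all but finitely many points of $\Lambda(P_i)$. Enlarging $K$ can only lower the degrees in the theorem, so we may assume that $K$ contains the exceptions. By induction on the level, $K^{\unr}(\xi_i)$ is then the tame extension of $K^{\unr}$ whose value group is generated by $\val(K^\times)$ and $\val(\xi_i)$.

If $I$ is empty, the ramification index of $K(\xi)/K$ is thus the least common multiple of the denominators of the $\val(\xi_i)/\val(\pi)$. Let $\ell$ be a prime factor of $d_1$. By lemma \ref{discrete}, the exponent of $\ell$ in the $i$-th denominator is bounded if $\ell \nmid d_i$. If $\ell \mid d_i$, it tends to infinity with $m_i$, and for large $m_i$ it drops by at least $j$ when we apply $P_i^{\circ j}$. For large levels we get $[K(\xi):K(F^{\circ j}(\xi))] \geq \ell^j$.

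Assume now that $I$ is nonempty. Fix $k \geq 1$, and a rational $\eps>0$ such that $d_i^k \eps<\val(\pi)$ for $i \in I$. For $i \in I$, let $D_i$ be the disk $\val(x-\xi_i) \geq \eps$. It has two properties.
\begin{enumerate}
\item \emph{If $m_i \geq k$, then $D_i$ contains at least $p^k$ roots of $P_i^{\circ m_i}$.} Indeed, $P_i^{\circ k}$ is a series in $T^{p^k}$ modulo $\pi$. In $P_i^{\circ k}(\xi_i+Y)-P_i^{\circ k}(\xi_i)$, the coefficient of $Y^l$ is thus divisible by $\pi$ for $l<p^k$, and it is a unit for $l=d_i^k$. The Newton polygon gives the claim.
\item \emph{There is $j$, independent of $\xi$, such that $P_i^{\circ j}$ is constant on $D_i \cap \Lambda(P_i)$.} Indeed, as in \S 5 of \cite{B16}, we have $|P_i(x)-P_i(y)| \leq |x-y| \cdot \max(|\pi|,|x-y|)$, and we apply lemma \ref{discrete}.
\end{enumerate}

Let $E/K$ be a finite Galois extension containing all the $\xi_i$, let $E_0$ be its maximal unramified subextension, let $e=[E:E_0]$ and let $\varpi$ be a uniformizer of $E$. Write $\xi_i=g_i(\varpi)$, where $g_i \in T \cdot \OO_{E_0}\dcroc{T}$ has Teichm\"uller coefficients. The Weierstrass degree of $g_i$ is $e \cdot \val(\xi_i)/\val(\pi)$. By lemma \ref{discrete}, $P_i^{\circ m_i} \circ g_i$ has at most $Ce$ zeroes in $D$, counted with multiplicity, where $C$ is independent of $\xi$ and $k$.

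For large levels, $0 \notin D_i$. There is then a largest closed disk $A$ centered at $\varpi$ such that $g_i(A) \subset D_i$ for all $i \in I$, and it does not contain $0$. Let $H$ be the group of those $\sigma \in \Gal(E/E_0)$ for which $\sigma(\varpi) \in A$. It lies in the wild inertia group, so it fixes $\xi_i$ for $i \notin I$. For $i \in I$ we have $H\xi_i \subset D_i$. By (2), $H$ fixes $F^{\circ j}(\xi)$.

By maximality of $A$, there is $i \in I$ such that $g_i(A)=D_i$. Let $\delta$ be the degree of $g_i : A \to D_i$. By (1), $A$ contains at least $\delta p^k$ zeroes of $P_i^{\circ m_i} \circ g_i$. The same holds for each of its $e/|H|$ conjugates over $E_0$, which are disjoint. Hence $\delta p^k/|H| \leq C$. Finally, $g_i$ maps the $|H|$ points of $H\varpi \subset A$ to $H\xi_i$, so that
\[ [K(\xi):K(F^{\circ j}(\xi))] \geq |H\xi_i| \geq |H|/\delta \geq p^k/C. \]
As $k$ is arbitrary, the theorem follows.
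\end{proof}

\section{Moving coordinates}
\label{secmove}

We treat points that lie on a subvariety and points that approach it at the same time by using ultrafilters, in the spirit of the model-theoretic approach \cite{Sca} to the Tate-Voloch conjecture. If $\UU$ is an ultrafilter on $\Lambda$, then
\[ \pp = \{ G \in \OO_K\dcroc{T_1,\dots,T_n} \text{ such that } \lim\nolimits_{\UU} |G(\xi)|=0 \} \]
is a prime ideal that does not contain $\pi$. The corresponding ideal for a finite extension of $K$ lies over $\pp$. For $K$ large enough, the zero set $Z$ of $\pp$ is therefore irreducible and independent of $K$.

\begin{defi}
An irreducible subvariety of $D^n$ is \emph{accessible} if it arises in this way from an ultrafilter on $\Lambda$.
\end{defi}

If $Z$ is accessible, then so is the Zariski closure of its image under a coordinate projection. We are going to prove that accessible subvarieties are linear.

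Let $Z \subset D^n$ be irreducible, with ring $R$. Let $R_j \subset R$ be the image of the ring $\OO_K\dcroc{P_1^{\circ j}(T_1),\dots,P_n^{\circ j}(T_n)}$, and let $\KK_j$ be its fraction field. The $R_j$ form a decreasing sequence, and $R$ is finite over each of them. We get finite maps $q_j : \Zt \to \Zt_j$ between the normalizations. The \emph{class} of $z \in \Zt$ is the increasing union of the sets $q_j^{-1}(q_j(z))$. Each $L_i(x_i)$ is constant on classes.

We say that the index $i$ \emph{moves} if the nondecreasing sequence $[\KK_j(x_i):\KK_j]$ is unbounded.

\begin{prop}\label{somemove}
If $n \geq 1$, if $Z$ is accessible and if no $x_i$ is constant, then some index moves.
\end{prop}

\begin{proof}
The level of each $\xi_i$ tends to infinity along $\UU$, since otherwise $\xi_i$ would be constant on a member of $\UU$, and $x_i$ would be constant. Suppose that $[\KK_j(x_i):\KK_j] \leq N$ for all $i$ and $j$. For given $i$ and $j$, the ideal $\pp$ then contains a series $\sum_{l \leq N'} A_l(F^{\circ j}(T))T_i^l$ with $N' \leq N$, whose leading coefficient $A_{N'}(F^{\circ j}(T))$ is not in $\pp$.

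Consider the polynomial $\sum_l A_l(F^{\circ j}(\xi))Y^l$. Along $\UU$, its value at $\xi_i$ tends to $0$ and its leading coefficient does not. So the distance from $\xi_i$ to its set of roots tends to $0$. The conjugates of $\xi_i$ over $K(F^{\circ j}(\xi))$ are at the same distance from this set, and belong to $\Lambda(P_i)$. By lemma \ref{discrete}, there are at most $N$ of them for $\UU$-almost all $\xi$. For every $j$, we thus have $[K(\xi):K(F^{\circ j}(\xi))] \leq N^n$ for $\UU$-almost all $\xi$. This contradicts theorem \ref{degree}.
\end{proof}

\begin{lemm}\label{moving}
If $i$ moves, then
\begin{enumerate}
\item $x_i$ takes infinitely many values on every class;
\item $\pi,x_i$ is part of a system of parameters of $\Rt$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\chi_j \in \Rt_j[Y]$ be the minimal polynomial of $x_i$. By Weierstrass division, it divides $P_i^{\circ j}(Y)-P_i^{\circ j}(x_i)$ in $\Rt_j\dcroc{Y}$. Specialize at $q_j(z)$. The roots lie in the fiber of $L_i$ through $x_i(z)$, and by lemma \ref{crit} their multiplicities are bounded independently of $j$. Since $\deg \chi_j \to +\infty$, item (1) follows from (V2).

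For (2), let $\mathcal{W}$ be the finite set of valuations of $\KK$ attached to the minimal primes of $\pi\Rt$, normalized so as to extend $\val$. We must show that $w(x_i)=0$ for all $w \in \mathcal{W}$. Suppose that $w(x_i)>0$, and let $\eps$ be the least positive value taken by $x_i$ on $\mathcal{W}$. Every extension $w'$ to $\KK$ of the restriction of $w$ to $\KK_j$ belongs to $\mathcal{W}$. It satisfies $w'(P_i^{\circ j}(x_i))>0$, hence $w'(x_i)>0$, and so $w'(x_i) \geq \eps$. All the roots of $\chi_j$ in an algebraic closure of the $w$-adic completion of $\KK_j$ therefore have valuation $\geq \eps$. They are distinct, and they have the same image under $P_i^{\circ j}$, hence under $L_i$. But over any complete field, the fibers of $L_i$ in the disk $\val \geq \eps$ have cardinality at most the Weierstrass degree of $L_i$ on this disk. So $\deg \chi_j$ is bounded, a contradiction.
\end{proof}

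\section{Critical points}
\label{seccrit}

In this {\S}, $Z \subset D^n$ is irreducible and no $x_i$ is constant. We assume that the index $1$ moves, that $P_1$ is not \'etale, and that $dx_1$ is a $\KK$-linear combination of the other $dx_i$.

Write $dx_1=\sum_{i \in J} b_i dx_i$, where $1 \notin J$, the $dx_i$ with $i \in J$ are independent, and $b_i \in \KK^\times$. We may assume that $2 \in J$. Let $b=b_2$ and
\[ a_j = b \cdot (P_1^{\circ j})'(x_1) / (P_2^{\circ j})'(x_2). \]
This is a coefficient in the expression of $dP_1^{\circ j}(x_1)$ in terms of the $dP_i^{\circ j}(x_i)$ with $i \in J$. Therefore $a_j \in \KK_j$.

A \emph{divisor} is a height one prime $\Delta$ of $\Rt$ that does not contain $\pi$, or its zero set. We say that $x_i$ is \emph{constant along} $\Delta$ if its image in the residue field is algebraic over $K$. Its values on $\Delta$ then form one Galois orbit, and we say that $x_i$ is \emph{critical along} $\Delta$ if they are critical points of $L_i$. By lemma \ref{crit}, the order of $(P_i^{\circ j})'(x_i)$ along $\Delta$ is independent of $j \gg 0$, and it is positive exactly when $x_i$ is critical along $\Delta$. Let $o(\Delta)$ be the value of $\ord_\Delta(a_j)$ for $j \gg 0$.

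\begin{lemm}\label{order}
If $x_1$ is constant along $\Delta$, then $o(\Delta)=0$.
\end{lemm}

\begin{proof}
Let $\Sigma$ be the set of divisors $\Delta'$ such that $\Delta' \cap \Rt_j = \Delta \cap \Rt_j$ for $j \gg 0$. Since $P_i^{\circ j}(x_i) \in R_j$, a coordinate $x_i$ that is constant along one member of $\Sigma$ is constant along all of them, and the values of $L_i(x_i)$ on their union form one Galois orbit. By the going-down theorem, this union contains the class of any point of $\Delta$. Lemma \ref{moving}(1) now shows that $\Sigma$ is infinite.

By lemma \ref{crit}, the coordinates $x_1$ and $x_2$ are critical along only finitely many members of $\Sigma$. We can thus find $\Delta' \in \Sigma$ along which neither is critical and $b$ is a unit, so that $o(\Delta')=0$. Since $a_j \in \KK_j$, we also have $o(\Delta)=0$.
\end{proof}

\begin{prop}\label{pair}
There is a nonzero $G \in \OO_K\dcroc{T_1,T_2}$ such that $G(x_1,x_2)=0$.
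\end{prop}

\begin{proof}
By lemma \ref{moving}(2), $\Rt$ is finite over some $\OO_K\dcroc{x_1,t_2,\dots,t_r}$. Since $P_1$ is not \'etale, $L_1$ has infinitely many critical points, and there are infinitely many divisors $\Delta$ along which $x_1$ is critical. Discard the finitely many along which $b$ is not a unit or the above extension is ramified. By lemma \ref{order}, \emph{$x_2$ is critical along all the remaining ones}.

Let $\delta=\partial/\partial t_l$. For each remaining $\Delta$, this derivation preserves the local ring $\Rt_\Delta$ and its maximal ideal, which is generated by a polynomial in $x_1$. It thus acts on the residue field, where it kills the algebraic element $x_2$. So $\delta(x_2)$ vanishes along infinitely many divisors, and is zero. The coefficients of the minimal polynomial of $x_2$ over $\OO_K\dcroc{x_1,t_2,\dots,t_r}$ are then killed by every $\partial/\partial t_l$, and belong to $\OO_K\dcroc{x_1}$.
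\end{proof}

\begin{prop}\label{curve}
If $n=2$, then $Z$ is linear.
\end{prop}

\begin{proof}
Here $\Zt$ is a smooth curve, on which nonconstant elements of $\KK$ have finite fibers. The classes are infinite, so $x_2$ takes infinitely many values on them, and by (V2) the index $2$ moves as well. Hence $\Rt$ is finite over both $\OO_K\dcroc{x_1}$ and $\OO_K\dcroc{x_2}$. Consider the meromorphic function
\[ a = b \cdot \frac{L_1'(x_1)}{L_2'(x_2)} = a_j \cdot \frac{\lambda_2^j \cdot L_1'(P_1^{\circ j}(x_1))}{\lambda_1^j \cdot L_2'(P_2^{\circ j}(x_2))} \]
on $\Zt$. By lemma \ref{order}, it has neither zeroes nor poles. By the second formula, it is constant on classes.

We claim that $a \in \KK$. Let $\kappa_1$ and $\kappa_2$ be given by lemma \ref{growth}. The claim is symmetric, so in proving it we may assume that $\kappa_1 \leq \kappa_2$. Write $b=u/v$ with $u \in \Rt$ and $v \in \OO_K\dcroc{x_2}$. If $\Tr$ is the trace along the finite flat map $x_2 : \Zt \to D$, then for $w \in \Rt$ we have
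\[ \Tr(aw) \cdot v \cdot L_2' = \Tr\big(uwL_1'(x_1)\big). \]
There is $N$ such that $x_1^N \in (\pi,x_2)$. For small $t$, the condition $\val(x_2) \geq t$ thus implies $\val(x_1) \geq t/N$, and the norm $\|\cdot\|_t$ of the right hand side is at most a constant times $t^{-\kappa_1}$. On the other hand $\|vL_2'\|_t$ is at least a positive constant times $t^{-\kappa_2}$. Hence the holomorphic function $\Tr(aw)$ is bounded. As this holds for all $w$ and the trace form is nondegenerate, $a \in \KK$.

Since $a$ is constant on an infinite set, it is a constant. We have $dL_1(x_1)=a \cdot dL_2(x_2)$, so by (V4) there is a constant $s$ such that $L_1(x_1)=aL_2(x_2)+s$. It remains to see that $s=0$.

We saw in the previous proof that $x_2$ is critical at all but finitely many of the points where $x_1$ is. By lemma \ref{crit}, there are then nonzero numbers $v_1$ and $v_2$ such that
\[ \lambda_1^{-m}v_1 = a\lambda_2^{-m'}v_2+s \]
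for infinitely many $m \geq 0$ and suitable $m' \geq 0$. Comparing valuations shows that for large $m$, the pairs $(m,m')$ lie on a line of positive rational slope. We obtain an equality $A_1\beta_1^l - A_2\beta_2^l=s$ for infinitely many $l \geq 0$, with $|\beta_1|=|\beta_2|>1$. By the Skolem-Mahler-Lech theorem \cite{Lec}, a linear recurrence sequence in characteristic $0$ with infinitely many zeroes vanishes on an arithmetic progression. As neither $\beta_1$ nor $\beta_2$ is a root of unity, this forces $s=0$.
\end{proof}

\section{Straightening a flow}
\label{secetale}

We now deal with the \'etale case. An index $i$ is \emph{free} for $Z$ if $dx_i$ is not a $\KK$-linear combination of the differentials of the other coordinates. The way in which we produce constant vector fields below is in the tradition of \cite{Ax} and \cite{PZ}.

\begin{prop}\label{straight}
Let $Z \subset D^n$ be accessible, and let $I$ be the set of indices that move. Assume that $I$ is nonempty and that $P_i$ is \'etale for all $i \in I$. There is an accessible $Z^* \subset D^n$ that has a free index, and that is linear if and only if $Z$ is.
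\end{prop}

We prepare the proof with two lemmas. Let $r=\dim Z$, let $R_j'=R_j[x_i, i \notin I]$, let $\KK_j'$ be its fraction field and let $\CC=\cap_j \KK_j'$. The degrees $[\KK_j':\KK_j]$ are bounded, so $[\KK:\KK_j'] \to +\infty$. Let $\omega_i=L_i'(x_i)dx_i$ if $i \in I$, and $\omega_i=dx_i$ otherwise. If $i \in I$, then $L_i'$ is a unit of $\OO_K\dcroc{T}$ and
\[ \omega_i = \lambda_i^{-j} \cdot L_i'(P_i^{\circ j}(x_i)) \cdot dP_i^{\circ j}(x_i). \]
Thus the $\omega_i$ span the differentials of $\KK$, and they are defined over every $\KK_j'$. Choose a basis among them. In this basis, the coordinates of each $\omega_i$, and of $dg$ for $g \in \CC$, belong to $\CC$. The $\CC$-span $\mathcal{D}$ of the dual basis therefore consists of derivations $\delta$ of $\KK$ that preserve $\CC$ and satisfy $\omega_i(\delta) \in \CC$. Let $\mathcal{F}$ be the subspace of those $\delta \in \mathcal{D}$ that kill $\CC$.

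\begin{lemm}\label{fields}
The space $\mathcal{F}$ is nonzero. Its image in $\CC^n$ under $\delta \mapsto (\omega_i(\delta))_i$ has a basis made of vectors of $K^n$ that are supported on $I$.
\end{lemm}

\begin{proof}
If $\mathcal{F}=0$, there are $g_1,\dots,g_r \in \CC$ with independent differentials. Let $U$ be a nonempty Zariski open subset of $Z$ on which $g=(g_1,\dots,g_r)$ is defined and \'etale. The fibers of $g$ on $U$ are finite, because a subvariety has finitely many isolated points. By (V3), there is $z \in U$ such that for every $j$, the fiber through $z$ of the map given by $R_j' \subset R$ has $[\KK:\KK_j']$ points, lies in $U$, and is mapped by $g$ to $g(z)$. This is a contradiction.

Let $\delta \in \mathcal{F}$ and $\delta' \in \mathcal{D}$. The bracket $[\delta',\delta]$ kills $\CC$. Since $\omega_i$ is closed,
\[ \omega_i([\delta',\delta]) = \delta'(\omega_i(\delta)) - \delta(\omega_i(\delta')) = \delta'(\omega_i(\delta)). \]
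The image of $\mathcal{F}$ in $\CC^n$ is therefore stable under the coordinatewise action of $\mathcal{D}$. Its basis in reduced echelon form is then killed by $\mathcal{D}$, so its entries lie in $K$. If $i \notin I$, then $x_i \in \CC$ and $\omega_i(\delta)=0$.
\end{proof}

Let $B \subset I$ be the set of pivots of this basis, which is nonempty. We get a basis $(\delta_b)_{b \in B}$ of $\mathcal{F}$ such that $a_{ib}=\omega_i(\delta_b)$ belongs to $K$, and such that $(a_{ib})_{i,b \in B}$ is the identity matrix. For $i \notin B$, the analytic function
\[ s_i = L_i(x_i) - \sum_{b \in B} a_{ib}L_b(x_b) \]
is killed by all the $\delta_b$.

\begin{lemm}\label{newcoord}
There exist $j \geq 0$ and $w_i \in \MM_{\Rt}$ such that $L_i(w_i)=\lambda_i^j s_i$ for all $i \in I \setminus B$.
\end{lemm}

\begin{proof}
By definition of $\mathcal{F}$, there is a tuple $g$ of $r-|B|$ elements of $\CC$ whose differentials are independent and have as common kernel the span of the $\delta_b$. Let $z_0$ be a smooth point of $Z$ at which $g$ is defined and is a submersion. Near $z_0$, each $s_i$ is a function of $g$. After clearing denominators, the equation $g(z)=g(z')$ defines a subvariety of $Z \times Z$ that is smooth of dimension $r+|B|$ at $(z_0,z_0)$. Let $W$ be its irreducible component through this point. By (V4), we have $s_i(z)=s_i(z')$ on all of $W$. In other words, writing $x_i'$ for the coordinates of $z'$,
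\begin{equation}\label{eqW}
L_i(x_i') = s_i(z) + \sum_{b \in B} a_{ib}L_b(x_b') \qquad \text{on $W$, for all $i \notin B$.}
\end{equation}

By lemma \ref{finite}, the map $W \to Z \times D^B$ given by $(z,z') \mapsto (z,x_B')$ is finite. Both sides have the same dimension, so the normalization of the ring of $W$ is a finite extension of the normal domain $\Rt\dcroc{T_B}$. By (\ref{eqW}) and lemma \ref{descent}, there are $j$ and $\Psi_i \in \Rt\dcroc{T_B}$ such that $P_i^{\circ j}(x_i')=\Psi_i(x_B')$. We get $L_i(\Psi_i)=\lambda_i^j(s_i+\sum_b a_{ib}L_b(T_b))$ on $\Zt \times D^B$, and we let $w_i=\Psi_i(0)$.
\end{proof}

\begin{proof}[Proof of proposition \ref{straight}]
Let $w_i$ be given by lemma \ref{newcoord} if $i \in I \setminus B$, and let $w_i=x_i$ otherwise. The functions $L_i(w_i)$ span the same space as the $L_i(x_i)$. By lemma \ref{finite}, the map $w : \Zt \to D^n$ is finite. Its image $Z^*$ is irreducible of dimension $r$, and it is linear if and only if $Z$ is. If $b \in B$, then $\delta_b$ kills $w_i$ for $i \neq b$ and does not kill $w_b$, so $b$ is free for $Z^*$.

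We check that $Z^*$ is accessible. Let $\UU$ be an ultrafilter that gives rise to $Z$. By lemma \ref{loja}, there are points $z_\xi \in \Zt$ such that $\lim_{\UU} |x(z_\xi)-\xi|=0$. Then $\lim_{\UU} |G(z_\xi)|>0$ for every nonzero $G \in R$. The same holds for nonzero $G \in \Rt$, since such a $G$ divides a nonzero element of $R$.

By lemma \ref{flow}, $L_i(x_i(z_\xi))$ tends to $0$ for $i \in I$. Hence so does $L_i(w_i(z_\xi))$. By the same lemma, and since $w_i=x_i$ for $i \notin I$, there are points $\xi^* \in \Lambda$ with $\lim_{\UU} |w(z_\xi)-\xi^*|=0$. For $G \in \OO_K\dcroc{T_1,\dots,T_n}$, we thus have $\lim_{\UU}|G(\xi^*)|=0$ if and only if $G(w)=0$ in $\Rt$. The image of $\UU$ under $\xi \mapsto \xi^*$ therefore gives rise to $Z^*$.
\end{proof}

\section{Unlikely intersections}
\label{secmain}

We now assemble the results above, and prove theorems A, B and C.

\begin{theo}\label{acclin}
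If $Z \subset D^n$ arises from an ultrafilter $\UU$ on $\Lambda$, then $Z$ is linear and $Z \cap \Lambda \in \UU$.
\end{theo}

\begin{proof}
We prove that $Z$ is linear by induction on $n$, the case $n=0$ being trivial. Two situations are immediate.

(1) \emph{The $L_i(x_i)$ are linearly dependent.} Say that $L_n(x_n)$ is a combination of the others. By lemma \ref{finite}, the projection of $Z$ to $D^{n-1}$ is finite. Its image is accessible, hence linear, and has the same dimension as $Z$. So $Z$ is linear. This covers the case where some $x_i$ is constant, because that constant belongs to $\Lambda(P_i)$ by lemma \ref{discrete}.

(2) \emph{Some index, say $n$, is free.} There is a derivation of $\KK$ that sends $x_n$ to $1$ and kills the other $x_i$, so $\pp$ is stable under $\partial/\partial T_n$. By Taylor's formula, $Z=Z' \times D$. The variety $Z'$ is accessible, hence linear, and so is $Z$.

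If neither (1) nor (2) holds, some index moves by proposition \ref{somemove}. If $P_i$ is \'etale for all moving $i$, then (2) applies to the variety $Z^*$ of proposition \ref{straight}, and $Z$ is linear. Otherwise we are in the setting of \S\ref{seccrit}, after renumbering. If $n=2$, we use proposition \ref{curve}. If $n \geq 3$, then by proposition \ref{pair} the closure of the projection of $Z$ to $D^2$ is a curve. This curve is accessible, hence linear by induction, and we are back in case (1).

Now choose $B$ as in \S\ref{secspecial}, and apply lemma \ref{loja} with $t=T_B$. We get points $z_\xi \in Z$ that have the same coordinates in $B$ as $\xi$, with $\lim_{\UU}|z_\xi-\xi|=0$. These points are preperiodic, so by lemma \ref{discrete} we have $z_\xi=\xi$ for $\UU$-almost all $\xi$.
\end{proof}

\begin{theo}\label{main}
Let $X \subset D^n$ be the zero set of $G_1,\dots,G_s \in \OO_K\dcroc{T_1,\dots,T_n}$. There exist $\eps>0$ and a finite union $Y \subset X$ of special subvarieties such that every $\xi \in \Lambda$ with $\max_l|G_l(\xi)|<\eps$ belongs to $Y$.
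\end{theo}

\begin{proof}
If not, the sets $\{\xi \in \Lambda \setminus Y$ such that $\max_l |G_l(\xi)|<\eps\}$ are all nonempty. They are stable under finite intersections, so they belong to some ultrafilter $\UU$. The subvariety $Z$ that arises from $\UU$ is contained in $X$, and it is special by theorems \ref{acclin} and \ref{linspecial}. By construction, $\Lambda \setminus Z$ then belongs to $\UU$. This contradicts theorem \ref{acclin}.
\end{proof}

\begin{coro}\label{invariant}
If an irreducible subvariety $Z \subset D^n$ is preperiodic under $F$, then it is special.
\end{coro}

\begin{proof}
By theorem \ref{main}, it suffices to show that $Z \cap \Lambda$ is Zariski dense in $Z$. We use induction on $\dim Z$. The map $F$ is finite and $F^{-1}(\Lambda)=\Lambda$. After replacing $Z$ by one of its images and $F$ by an iterate, we may therefore assume that $F(Z)=Z$. If all the $x_i$ are nilpotent modulo $\pi$, then $F^{\circ j} \to 0$ uniformly on $Z$, and $Z=\{0\}$. Otherwise, by lemma \ref{annulus}, some $x_i$ takes infinitely many values in $\Lambda(P_i)$. The sets $\{P_i^{\circ m}(x_i)=0\}$ have pure codimension $1$ in $Z$ and are mapped into themselves by $F$, so their components are preperiodic. As $m$ varies, we get infinitely many such components. Their union is dense in $Z$, and the induction hypothesis applies to each of them.
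\end{proof}

\begin{coro}\label{common}
Let $P$ and $Q$ be admissible. If $h \in \OO_K\dcroc{T}$ sends infinitely many points of $\Lambda(P)$ into $\Lambda(Q)$, then $L_Q \circ h=cL_P$ for some $c \in K$. If $\Lambda(P) \cap \Lambda(Q)$ is infinite, then $P$ and $Q$ commute, and they have a common iterate or are endomorphisms of the same formal group.
\end{coro}

\begin{proof}
By theorem \ref{main}, the graph of $h$ is special, hence linear. If $h(T)=T$, then $c=1$, and we apply proposition \ref{lubin} and theorem \ref{ritt}.
\end{proof}

\begin{rema}\label{semiconj}
Suppose that $Q_i \circ h_i=h_i \circ P_i$, where $P_i$ is admissible and $Q_i,h_i \in T \cdot \OO_K\dcroc{T}$ are nonzero modulo $\pi$. If $h_i(x)$ is a root of an iterate of $Q_i$, then the $P_i$-orbit of $x$ eventually stays in the finite set of roots of $h_i$. So the roots of the iterates of $Q_i$ form the set $h_i(\Lambda(P_i))$. By pulling back along $(h_1,\dots,h_n)$, we see that theorem A holds for the $Q_i$, with special subvarieties replaced by their images. This applies to the Chebyshev polynomial $T^3+6T^2+9T$ over $\mathbf{Q}_3$ of \S 6 of \cite{B16}, which has a double root.
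\end{rema}

Our last statement makes theorem A explicit for a series that does not come from a formal group.

\begin{prop}\label{example}
Let $p \neq 2$ and $P_1=\dots=P_n=P$, where $P(T)=pT+T^2$. Then $P$ is admissible, and every special subvariety is an irreducible component of a set defined by equations of the form $P^{\circ j}(x_i)=0$ and $P^{\circ j}(x_i)=P^{\circ k}(x_b)$.
\end{prop}

\begin{proof}
The only critical point of $P$ is $-p/2$. Its image is $-p^2/4$, and $|P(x)|=|px|$ when $|x|<|p|$, so its orbit avoids $0$. Hence $P$ is admissible. It is not \'etale, so it does not come from a formal group. If $h$ is a series as in type (b), then $L \circ h=\nu L$ with $\nu \neq 0$. As in the proof of theorem \ref{ritt}, the set $\{p^{-i}L(-p/2)\}_{i \geq 0}$ of critical values of $L$ is stable under division by $\nu$. So $\nu=p^k$ for some $k \geq 0$, and $h=P^{\circ k}$.
\end{proof}

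For $p=2$, the same polynomial is $(1+T)^2-1$, and further special subvarieties appear, such as the surface $(1+x_1)(1+x_2)=1+x_3$.

\end{document}
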